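\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\val}{\operatorname{val}}
\newcommand{\bval}{\overline{\operatorname{val}}}
\newcommand{\amax}{\alpha_{\max}}

\begin{document}

\title{Almost-Linear Decision Trees for Real-Weight Minimum-Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study minimum-cost flow on a directed graph whose costs, capacities and demands are all real numbers. We show that $m^{1+o(1)}$ comparisons between sums of input numbers determine an optimal flow, improving on the $\tilde O(m^2)$ comparisons of Orlin's algorithm (1993). This is a bound on the depth of a linear decision tree, not on running time, and it is optimal up to the $m^{o(1)}$ factor. The main ingredient is a self-adjusting hierarchy that learns the costs of cycles and the demands of cuts at all scales at once.
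\end{abstract}

\section{Introduction}

Are real edge weights harder than small integer weights? For single-source shortest paths with negative weights, we now know that they are essentially not. Polynomially bounded integer weights admit an $\tilde O(m)$ time algorithm\footnote{Graphs have $n$ vertices and $m$ edges, $\tilde O(\cdot)$ hides powers of $\log m$, and logarithms are binary.}~\cite{BNW}. For real weights, Fineman~\cite{Fin} was the first to beat Bellman-Ford. After improvements by Huang, Jin and Quanrud~\cite{HJQ1,HJQ2}, the shortcutting method of Li, Li, Rao and Zhang~\cite{LLRZ} gave $\tilde O(n^{2.5})$ time, and refinements of it gave $n^{2+o(1)}$~\cite{LLZ,KS} and finally $m^{1+o(1)}$~\cite{HLLZ}. For minimum-cost flow, which contains shortest paths, maximum flow, assignment and optimal transport, the gap is still wide. Polynomially bounded integer data can be handled in $m^{1+o(1)}$ time~\cite{CKL}, and a recent preprint obtains near-linear time~\cite{NearLinear}. For real data, the first strongly polynomial algorithm is due to Tardos~\cite{Tardos}, and the best published bound for general instances is Orlin's $O(m\log n\,(m+n\log n))$~\cite{Orlin}.

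The literature offers no subquadratic bound even if we only count comparisons, that is, in the \emph{linear decision tree} model. This is the model in which Fredman~\cite{Fredman} first broke the cubic barrier for all-pairs shortest paths, and in which Kane, Lovett and Moran~\cite{KLM} obtained near-optimal bounds for that problem and for $k$-SUM. The general tool here is point location, which finds the sign of the cost of every cycle with $m^{2+o(1)}$ comparisons~\cite{HKLM}. That approach cannot go further. On a ring of $m/2$ pairs of parallel edges, these signs encode an arbitrary threshold function of $m/2$ variables, so finding them takes $\Omega(m^2)$ comparisons~\cite{DL}.

In this work, we determine the decision tree complexity of minimum-cost flow up to a subpolynomial factor.

\begin{theorem}\label{thm:main}
For every directed graph with $m$ edges, there is a deterministic linear decision tree of depth $m\cdot2^{O(\sqrt{\log m\log\log m})}$ that solves minimum-cost flow on this graph for all real costs, capacities and demands.
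\end{theorem}

Depth $\Omega(m)$ is necessary, since $m/2$ disjoint two-edge cycles of unit capacity already have $2^{m/2}$ possible optimal flows. Theorem~\ref{thm:main} also rules out proving an $m^{1+\Omega(1)}$ lower bound for real-weight flows by counting comparisons.

We stress that the theorem falls short of an almost-linear \emph{time} algorithm. It bounds neither the additions that form each comparison nor the work of choosing the next comparison, and we do not know how to make that choice efficiently.

\subsection{Our Techniques}

Let $x^*$ be the optimal flow of an uncapacitated instance, and let $s^*\ge0$ be the optimal reduced costs. Both vectors are hidden, but we can observe signed sums of their entries: the cost of a cycle is a sum of entries of $s^*$, and the demand across a cut is a sum of entries of $x^*$. For a threshold $\theta$, let $A(\theta)$ be the set of edges for which our comparisons so far prove $s^*(e)\le\theta$. We maintain, for every $\theta$, the cost of every cycle in $A(\theta)$ up to an error much smaller than $\theta$. We do the same for cuts and $x^*$. This knowledge proves new upper bounds, so the sets $A(\theta)$ grow and more cycles and cuts must be measured. Using the central path as a proof device, we show that the process can only stop when the optimal solution is determined.

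The difficulty is that there may be $m$ widely separated scales, and every edge may descend through all of them, creating a new cycle each time. To avoid $m^2$ measurements, we use the fact that each number $s^*(e)$ lives at only one scale. Take cycles that span the cycle space of $A(\alpha)$ and have low congestion. If only $k$ entries of $s^*$ lie in the range $(\beta,\alpha]$, then only $\tilde O(k)$ of these cycles have cost much larger than $\beta$. Modulo negligible cycles, the cycle space then has dimension $\tilde O(k)$, so any subrange needs only $\tilde O(k)$ further measurements, however many edges pass through it.

If we knew the scales of $s^*$, a balanced tree of ranges would finish the job. We do not, and large entries of $s^*$ can cancel around a cycle, so that a range looks empty while its subranges do not. We therefore build the tree online. A range is split only when it holds a \emph{certificate} that its upper part contains many entries of $s^*$, obtained either from its own measurements or from the certificates of its subranges. Splits discard work, and the analysis shows that this loses only a polylogarithmic factor per level.

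\subsection{Preliminaries}

The graph $G=(V,E)$ is fixed, has no isolated vertices, and $m$ is at least a large constant. The input consists of costs $c$, finite capacities, and demands $b$ summing to zero, where $b(v)$ is the required net inflow at $v$. A \emph{test} returns the sign of an affine function of the input with integer coefficients. A linear decision tree makes tests adaptively, and then either reports infeasibility or outputs an optimal flow as affine functions of the input. We describe our tree as an algorithm in which everything except tests is free.

Suppose that $G$ is strongly connected and has no capacities. A potential $\phi$ defines \emph{reduced costs} $c(u,v)+\phi(u)-\phi(v)$. A spanning tree $T$ determines one flow supported on $T$ and one vector of reduced costs vanishing on $T$. If both are non-negative, then both are optimal, and we call $T$ \emph{optimal}. Cycles may use edges backwards, in which case their costs count negatively. An input $(b,c)$ is \emph{generic} if $c>0$, no cycle has cost zero, and no nonempty proper subset of $V$ has total demand zero. For such an input, the support of an optimal flow connects $V$, and the edges of reduced cost zero form a forest. By complementary slackness, the optimal flow $x^*$ and the optimal reduced costs $s^*$ are then unique, and their supports are the optimal tree and its complement. The following reduction is standard.

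\begin{lemma}\label{lem:reduction}
To prove Theorem~\ref{thm:main}, it suffices to find the optimal tree within the stated number of tests for generic inputs on strongly connected graphs without capacities.
\end{lemma}
\begin{proof}
Test the sign of each cost. Replace each edge $e=(u,v)$ of capacity $a$ by a new vertex $w$ of demand $a$, an edge $(u,w)$ of cost $c(e)+|c(e)|$ and an edge $(v,w)$ of cost $|c(e)|$, and lower $b(v)$ by $a$. The flow on $(u,w)$ plays the role of the flow on $e$, and the objective changes by a constant. Then join a new vertex to and from all others by edges whose cost is one plus the sum of all other costs. An optimal flow uses these edges exactly when the original instance is infeasible. The new graph has $O(m)$ edges and non-negative costs.

Now add $\varepsilon^i$ to the cost of the $i$th edge and to the demand of the $i$th vertex, except that the last demand is adjusted to keep the sum zero. For all small $\varepsilon>0$, the input is generic and follows one and the same path in a given finite tree. The outcome of each test on this path is its outcome at $\varepsilon=0$ if that is nonzero, and is determined by its coefficients otherwise. The spanning tree we find is optimal for all small $\varepsilon>0$, and hence for $\varepsilon=0$.
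\end{proof}

From now on, all inputs are as in Lemma~\ref{lem:reduction}. The problem has two \emph{sides}, each with a subspace $U\subseteq\mathbb R^E$ and a hidden vector $z\ge0$.
\begin{enumerate}
\item On the \emph{cost side}, $U$ is the space of circulations, $z=s^*$, and $\amax=\sum_ec(e)$.
\item On the \emph{flow side}, $U$ is the space of potential differences $g(u,v)=\phi(v)-\phi(u)$, $z=x^*$, and $\amax=\sum_v|b(v)|$. We test the signs of all demands at the start.
\end{enumerate}
The \emph{value} of $g\in U$ is $\val(g)=\langle g,z\rangle$. It equals $\langle g,c\rangle$ on the cost side and $\langle\phi,b\rangle$ on the flow side, so it is a known linear function of the input. On both sides $z(e)\le\amax$, because every edge lies on a directed cycle and $x^*$ is supported on a tree.

A \emph{circuit} is a nonzero vector of $U$ with minimal support, scaled to have entries in $\{0,\pm1\}$. Circuits are signed cycles on the cost side and signed minimal cuts on the flow side, and their values are nonzero. A circuit is \emph{in} $H\subseteq E$ if its support is, and $H$ is \emph{independent} if it has no circuit. If $F$ is a maximal independent subset of $E$, then each $e\notin F$ has a \emph{fundamental circuit} $f_e$ in $F\cup\{e\}$ with $f_e(e)=1$, and every $g\in U$ equals $\sum_{e\notin F}g(e)f_e$. A \emph{$q$-combination} of vectors is a linear combination whose coefficients are integers with absolute values summing to at most $q$.

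\begin{fact}[Minty~\cite{Minty}]\label{fact:minty}
Fix a side and an edge $e$. Declare each other edge to be \emph{free}, \emph{deleted} or \emph{signed}, and prescribe a sign for each signed edge. Then there is either a circuit $g$ of this side that vanishes on the deleted edges, or a circuit $g$ of the other side that vanishes on the free edges, such that $g(e)=1$ and every nonzero entry of $g$ on a signed edge has the prescribed sign.
\end{fact}

\section{Low-Congestion Circuits}

This section makes no tests. We show how to span the circuits of a growing edge set, on either side, so that each edge is used few times. The cycle case of the first lemma is Rizzi's argument for light cycle bases~\cite{Rizzi}.

\begin{lemma}\label{lem:light}
Let $H\subseteq E$ have positive edge lengths summing to at most $\Phi$, and suppose that the vectors of $U$ supported in $H$ form a space of dimension $r\ge1$. Then $H$ has a circuit of length at most $C_0\Phi\log m/r$, where $C_0\ge1$ is an absolute constant.
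\end{lemma}
\begin{proof}
On the flow side, $G-H$ has $r+1$ connected components. Their boundaries have total length at most $2\Phi$, and each boundary contains a minimal cut.

On the cost side, view $H$ as an undirected multigraph. Repeatedly remove vertices of degree at most one, and suppress vertices of degree two, adding up the lengths. The result has a loop or has minimum degree at least three, so it has a cycle with $O(\log m)$ edges. Record this cycle, delete its longest edge, and repeat. Each round lowers the dimension by one, so we record $r$ cycles. Their total length is $O(\log m)$ times the deleted length.
\end{proof}

The next lemma combines the greedy spanner rule~\cite{ADDJS} with multiplicative weights. It can be seen as an online, spanning variant of low-congestion cycle covers~\cite{PY}.

\begin{lemma}[Online spanning]\label{lem:online}
Suppose that edges of $G$ arrive one at a time. There is a rule that \emph{proposes} at most one circuit per arrival, supported on the edges that have arrived, such that
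\begin{enumerate}
\item each edge lies in at most $\lambda=O(\log^3m)$ proposals, and
\item at all times, each circuit in the arrived set is a $P$-combination of proposals, where $P=m^{O(\log m)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Greedily maintain a maximal independent subset $F$ of the arrived edges. Every other arrived edge receives a \emph{tier} $i\ge0$. Let $H_i$ consist of $F$ and the edges of tier at least $i$. Let $\gamma=1/(4C_0\log m)$, and keep a length function $\ell_i$ for each tier, initially $\gamma2^{-i}$ on every edge. An arriving edge $e$ that does not join $F$ tries the tiers $i=0,1,\ldots$ in order. It succeeds at tier $i$ if $H_{i+1}\cup\{e\}$ has a circuit $g_e$ with $g_e(e)=1$ and $\ell_i$-length less than $1$. In that case, $e$ receives tier $i$, we propose $g_e$, and we multiply $\ell_i$ by $1+\gamma$ on the support of $g_e$.

We claim by induction that at most $m/2^i$ edges try tier $i$. If so, the total $\ell_i$-length stays at most $2\gamma m/2^i$, since each success adds less than $\gamma$. The edges that fail at tier $i$ form $H_{i+1}\setminus F$. The last edge to arrive in a circuit of $H_{i+1}$ is not in $F$, so it failed at tier $i$ when the rest of the circuit was already in $H_{i+1}$. Lengths only grow, so every circuit of $H_{i+1}$ has $\ell_i$-length at least $1$. Lemma~\ref{lem:light} gives $|H_{i+1}\setminus F|\le C_0\log m\cdot2\gamma m/2^i=m/2^{i+1}$, which proves the claim. In particular, all tiers are at most $\log m$.

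An edge has $\ell_i$-length below $1$ whenever a proposal of tier $i$ uses it. This happens $O(\gamma^{-1}\log m)$ times per tier, which gives the first property. For the second, let $g\in U$ be an integer vector supported in $H_i$. Subtracting $g(e)g_e$ for each $e$ of tier $i$ uses total coefficient at most $\|g\|_1$, and leaves a vector supported in $H_{i+1}$ whose $\ell_1$-norm is at most $m\|g\|_1$. Do this for $i=0,1,\ldots$ in turn. The last remainder is supported in $F$, so it is zero.
\end{proof}

\section{Measuring Circuits Across Scales}

At any moment, the \emph{cell} is the set of generic inputs consistent with all tests made so far. Branches with an empty cell are never followed. The \emph{scale} of a circuit $g$ is $|\val(g)|/(2m)$. Note that some edge $e$ of $g$ has $z(e)$ at least twice the scale of $g$.

Each side keeps a sorted list $\Theta$ of \emph{thresholds}, which are linear functions of the input. Initially $\Theta=\{\amax\}$, and $\amax$ always remains the largest threshold. Let $K=128m^3$. To \emph{measure} a circuit, we test the sign of its value, and insert its scale $v$ and also $v/K$ into $\Theta$ by binary search, identifying equal thresholds. For each new pair of adjacent thresholds, we then find the ratio of the smaller to the larger within an additive $\eta$, again by binary search. We fix $\eta=2^{-O(\log^3m)}$ in Section~\ref{sec:stop}; no bound on the number of measurements depends on it. For $\theta\in\Theta$, define
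\[ A(\theta)=\{e\in E\mid z(e)\le\theta\text{ for every input in the cell}\}. \]
These sets grow with $\theta$ and with time, and $A(\amax)=E$.

\begin{definition}
A side is \emph{$Q$-settled} if for every $\theta\in\Theta$, every circuit in $A(\theta)$ is a $Q$-combination of measured circuits of scale strictly less than $\theta$.
\end{definition}

The algorithm rests on two statements. The first is the subject of this section, and the second is proved in Section~\ref{sec:stop}.

\begin{theorem}\label{thm:settle}
There are numbers $Q=2^{O(\log^3m)}$ and $R=m\cdot2^{O(\sqrt{\log m\log\log m})}$, and a procedure for each side that, whenever it is called, measures circuits and returns with its side $Q$-settled. It measures at most $R$ circuits over all calls, no matter what tests are made between the calls.
\end{theorem}

\begin{theorem}\label{thm:stop}
If both sides are $Q$-settled, then all inputs in the cell have the same optimal tree.
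\end{theorem}

These imply Theorem~\ref{thm:main} as follows. Call the two procedures alternately, and stop when a call other than the first makes no measurement. Both sides are then $Q$-settled, so we output the common optimal tree and apply Lemma~\ref{lem:reduction}. There are at most $2R$ measurements, each using $O(\log R+\log(1/\eta))=O(\log^3m)$ tests.

We now fix a side and describe the procedure of Theorem~\ref{thm:settle}.

\paragraph{The hierarchy.} Let $B=2^{\lceil\sqrt{\log m\log\log m}\rceil}$ and $h=\lceil\log_Bm\rceil$. We maintain a rooted tree of \emph{nodes}. A node has a level $j\in\{0,\ldots,h\}$ and a \emph{range} $(\beta,\alpha]$, with \emph{top} $\alpha\in\Theta$ and \emph{floor} $\beta\in\Theta\cup\{0\}$. The top never changes, and the floor can only rise. If $j\ge1$, then the children have level $j-1$ and their ranges partition $(\beta,\alpha]$. Whenever we create a node, we also create a path of descendants below it, one per level, all with the same range.

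A node \emph{owns} the circuits that it measures. An owned circuit is \emph{high} if its scale exceeds the floor of the node. A circuit is \emph{available} to a node if the node owns it, or if it has been measured by any node and its scale is at most the floor. An available circuit stays available.

The root has level $h$ and range $(0,\amax]$. At the very start, it measures the fundamental circuits of a maximal independent subset of $E$, of which there are at most $m\le B^h$. It does nothing else. Every other node runs its own copy of Lemma~\ref{lem:online} on the edges of $A(\alpha)$, where $\alpha$ is its top. It is \emph{current} if all of these edges have arrived in its copy. The root is always current. Set
\[ Q_h=m,\qquad Q_j=2mP\,Q_{j+1},\qquad Q=Q_0=2^{O(\log^3m)}. \]
As long as some node is not current, pick such a node whose parent is current, and give it one more edge of $A(\alpha)$. Say that the node has level $j$. If a circuit is proposed, the node measures it, unless it is already a $2mQ_{j+1}$-combination of available circuits. By Lemma~\ref{lem:online} and the choice of the root's circuits,
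\begin{equation}\label{eq:current}
\parbox{0.85\textwidth}{if a node of level $j$ with top $\alpha$ is current, then every circuit in $A(\alpha)$ is a $Q_j$-combination of circuits available to that node.}
\end{equation}

\paragraph{Splitting.} A non-root node $\nu$ of level $j$ and range $(\beta,\alpha]$ \emph{splits} at a threshold $\beta'\in(\beta,\alpha)$ as follows. It issues the interval $(\beta',\alpha]$ as a \emph{certificate} of weight $B^j$, raises its floor to $\beta'$, and gets a new sibling with range $(\beta,\beta']$. Each child of $\nu$ whose range is not inside $(\beta',\alpha]$ is destroyed, together with its subtree. At most one destroyed child has its top $\alpha'$ above $\beta'$. We say that this child is \emph{replaced}, and we give $\nu$ a new child with range $(\beta',\alpha']$.

For an interval $J$, let $\pi_\nu(J)$ be the largest total weight of pairwise disjoint certificates inside $J$ that have been issued by proper descendants of $\nu$, including destroyed ones. This function is monotone and superadditive in $J$. There are two rules for splitting.
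\begin{enumerate}
\item[(a)] If $\nu$ owns $2B^j-1$ high circuits, it splits at the $B^j$th largest of their scales.
\item[(b)] If $\pi_\nu((\beta,\alpha])\ge3B^j$, take a family of certificates attaining this value. Scan it from the top until the scanned weight is at least $B^j$, and split at the lower end of the last scanned certificate.
\end{enumerate}
After each measurement by a non-root node, we check rule~(a) at that node, and then rule~(b) at its proper ancestors other than the root, from the bottom up. In rule~(a), all owned circuits are in $A(\alpha)$, so $\beta<\beta'\le\alpha/2$. In rule~(b), the scanned weight is less than $2B^j$, so weight at least $B^j$ remains in $(\beta,\beta']$, and again $\beta<\beta'<\alpha$.

\begin{lemma}\label{lem:invariants}
The following hold at all times.
\begin{enumerate}
\item For every input in the cell, a certificate of weight $W$ contains $z(e)$ for at least $W/\lambda$ edges $e$.
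\item A node of level $j$ has at most $2B^j$ high circuits. Once the rules have been checked, a node of level $0$ has none.
\item A non-root node $\nu$ of level $j$ with range $J$ has $\pi_\nu(J)\le4B^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under rule~(a), the node owns $B^j$ circuits of scale at least $\beta'$. Each contains an edge with $z(e)>\beta'$, and this edge is in $A(\alpha)$, so $z(e)\in(\beta',\alpha]$. An edge lies in at most $\lambda$ of these circuits. Under rule~(b), the new certificate contains disjoint earlier certificates of total weight at least $B^j$. This proves the first property by induction. The second follows from rule~(a), which leaves at most $B^j-1$ high circuits.

For the third, we show that $\pi_\nu(J)<3B^j$ between measurements. One measurement leads to at most one certificate per level, so it raises $\pi_\nu(J)$ by at most $\sum_{i<j}B^i\le B^j$. If rule~(b) then applies, the part split off has value at least $\pi_\nu(J)-2B^j$. By superadditivity, the remaining range has value at most $2B^j$.
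\end{proof}

When all nodes are current, the side is $Q$-settled. Indeed, each $\theta\in\Theta$ lies in the range $(\beta,\alpha]$ of a node of level $0$. This node has no high circuits, so all circuits available to it have scale at most $\beta<\theta$. Since $A(\theta)\subseteq A(\alpha)$, we can apply~\eqref{eq:current}.

It remains to count measurements. We first charge those of a node to the high circuits of its parent, using the pigeonhole argument of Kane, Lovett and Moran~\cite{KLM}. For a node $\kappa$ with parent $\nu$, let $r(\kappa)$ count the circuits that $\nu$ measures during the life of $\kappa$ and whose scale lies in the range of $\kappa$ at that moment. Let $\rho=\log(2mQ+1)=O(\log^3m)$.

\begin{lemma}\label{lem:child}
A node $\kappa$ of level $j<h$ makes at most $\rho\,(4B^{j+1}+r(\kappa))$ measurements.
\end{lemma}
\begin{proof}
Let $t_1,\ldots,t_d$ be the circuits that, at some moment in the life of $\kappa$, are owned by its parent $\nu$ and have scale above the floor of $\kappa$. Those that $\nu$ owned when $\kappa$ was created were high at that time. Those with scale above the top of $\kappa$ are all high at the last moment of its life. All others are counted by $r(\kappa)$, because floors only rise. Hence $d\le4B^{j+1}+r(\kappa)$.

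Let $g_1,\ldots,g_k$ be the circuits measured by $\kappa$, in order, so that $k\le m$. When $g_i$ is proposed, $\nu$ is current. By~\eqref{eq:current}, $g_i$ is a $Q_{j+1}$-combination of $t_1,\ldots,t_d$ and of previously measured circuits whose scales are at most the floor of $\kappa$. The latter are available to $\kappa$. Let $a_i\in\mathbb Z^d$ list the coefficients of $t_1,\ldots,t_d$.

If $k>\rho d$, then $2^k>(2mQ+1)^d$, so two distinct index sets give the same sum of the $a_i$. Cancelling common terms and solving for the last remaining one gives $a_i=\sum_{i'<i}\epsilon_{i'}a_{i'}$ for some $i$, with $\epsilon_{i'}\in\{0,\pm1\}$. Then $g_i-\sum_{i'<i}\epsilon_{i'}g_{i'}$ is an $mQ_{j+1}$-combination of circuits available to $\kappa$ when $g_i$ was proposed. The earlier $g_{i'}$ were available too, so $\kappa$ would not have measured $g_i$. Thus $k\le\rho d$.
\end{proof}

Let $\sigma(\nu)$ be the number of splits of a node $\nu$, say of level $j+1$. Each circuit counted by some $r(\kappa)$ is high when $\nu$ measures it, and stays high until the next split of $\nu$. Therefore, summing over all children that $\nu$ ever has,
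\begin{equation}\label{eq:arrivals}
\sum_\kappa r(\kappa)\le2B^{j+1}(\sigma(\nu)+1).
\end{equation}

\subsection{Bounding the Number of Splits}

Stop the process after any finite number of measurements. All sums below include destroyed nodes. For a node $\nu$ of level $j$, let $\pi(\nu)$ be the value of $\pi_\nu$ on its initial range, and define
\[ \omega(\nu)=\pi(\nu)+\sigma(\nu)B^{j-1}. \]

\begin{lemma}\label{lem:recurrence}
The children $\kappa$ of any node $\nu$ satisfy $\sum_\kappa\omega(\kappa)\le(16\rho+30)\,\omega(\nu)$.
\end{lemma}
\begin{proof}
Let the children have level $j$ and put $W=B^j$, so that $\omega(\nu)=\pi(\nu)+\sigma(\nu)W$. At most $\sigma(\nu)$ children are replaced. The final ranges of the others are pairwise disjoint, since a child destroyed without replacement lies below the floor of $\nu$ from then on. Call a child \emph{busy} if it splits or is replaced, and let $I$ be the number of busy children. The final range of a child that splits is a certificate of weight $W$. Hence
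\[ IW\le\pi(\nu)+\sigma(\nu)W=\omega(\nu). \]

The split points of a child $\kappa$ cut its initial range into \emph{pieces}, namely its final range and the initial ranges of the siblings that it creates. Each piece $J$ satisfies $\pi_\kappa(J)\le\pi_\nu(J)$. It also satisfies $\pi_\kappa(J)\le4W$ by Lemma~\ref{lem:invariants}, because descendants of $\kappa$ issue no certificates inside a piece after it is split off. Charge each piece to the child whose final or initial range it is, so that each child is charged at most twice. A busy child is charged at most $8W$ in total. The other children have fixed, pairwise disjoint ranges, so together they are charged at most $2\pi(\nu)$. Thus
\begin{equation}\label{eq:pieces}
\sum_\kappa\ \sum_{J\text{ a piece of }\kappa}\pi_\kappa(J)\le8IW+2\pi(\nu)\le10\,\omega(\nu).
\end{equation}
In a disjoint family attaining $\pi(\kappa)$, at most $\sigma(\kappa)$ certificates are not inside a piece, and each has weight at most $W/B$. It follows that
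\[ \sum_\kappa\omega(\kappa)\le10\,\omega(\nu)+\frac{2W}B\sum_\kappa\sigma(\kappa). \]

We finish by counting the splits of the children, and we may assume $I\ge1$. A split by rule~(b) creates a piece $J$ with $\pi_\kappa(J)\ge W$, so by~\eqref{eq:pieces} there are at most $10\,\omega(\nu)/W$ of them. A child makes at least $W$ measurements per split by rule~(a). Applying Lemma~\ref{lem:child} to the busy children and using~\eqref{eq:arrivals}, the number of these splits is at most
\[ \frac\rho W\big(4BWI+2BW(\sigma(\nu)+1)\big)\le\rho B\,(6I+2\sigma(\nu))\le\frac{8\rho B\,\omega(\nu)}W. \]
Hence $\frac WB\sum_\kappa\sigma(\kappa)\le(8\rho+10)\,\omega(\nu)$, and the lemma follows.
\end{proof}

The root never splits, and disjoint certificates have total weight at most $\lambda m$ by Lemma~\ref{lem:invariants}. So on each level, the values $\omega$ sum to at most $\Gamma=(16\rho+30)^h\lambda m$. The number $S_j$ of splits on level $j$ is then at most $\Gamma/B^{j-1}$. A node of level $j$ is created together with its parent, by a split of its parent, or by a split of a sibling. The number $D_j$ of such nodes therefore satisfies
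\[ D_j\le D_{j+1}+S_{j+1}+S_j,\qquad\text{and hence}\qquad D_j\le1+4\Gamma/B^{j-1}. \]
By Lemma~\ref{lem:child}, \eqref{eq:arrivals} and $B^h\le Bm$, the number of measurements on level $j<h$ is at most
\[ \rho\big(4B^{j+1}D_j+2B^{j+1}(S_{j+1}+D_{j+1})\big)=O(\rho B^2\Gamma). \]
Summing over the levels gives
\[ R=O\big(h\rho B^2(16\rho+30)^h\lambda m\big)=m\cdot2^{O(\sqrt{\log m\log\log m})}. \]
Only finitely many edges can be given to nodes between two measurements, so every call terminates. This completes the proof of Theorem~\ref{thm:settle}.

\section{Recovering the Optimal Tree}\label{sec:stop}

We now prove Theorem~\ref{thm:stop}. Assume that both sides are $Q$-settled, and set
\[ N=8m^2,\qquad M=8mQKN,\qquad\eta=\frac1{32mNQM^2(2R+1)}, \]
so that $K=16mN$. Fix a \emph{reference input} in the cell. We write $\bar\theta$ and $\bval(g)$ for thresholds and values at the reference input, and omit the bar for an arbitrary input in the cell. We first show that any two inputs in the cell look alike at each single scale.

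\begin{lemma}\label{lem:transfer}
Let $\theta\in\Theta$, and let $g$ be a $Q$-combination of measured circuits whose scales $v$ satisfy $\bar v\le M\bar\theta$. Then $\big|\val(g)/\theta-\bval(g)/\bar\theta\big|\le1/(8N)$.
\end{lemma}
\begin{proof}
Let $\varepsilon=(2R+1)\eta$. The ratio of a smaller threshold to a larger one is a product of at most $2R$ adjacent ratios, each in $[0,1]$, so it varies by at most $\varepsilon$ over the cell. If $v>\theta$, then $\bar\theta/\bar v\ge1/M$ and so $\theta/v\ge1/(2M)$. In either case, $|v/\theta-\bar v/\bar\theta|\le2M^2\varepsilon$. A measured circuit of scale $v$ has value $\pm2mv$, with the same sign throughout the cell. The total error is therefore at most $Q\cdot2m\cdot2M^2\varepsilon=1/(8N)$.
\end{proof}

Since $G$ is strongly connected and $c>0$, the reference input has a strictly positive feasible flow and strictly positive reduced costs. It therefore has a \emph{central path}~\cite{Wright}: for each $\mu>0$, there are a feasible flow $x_\mu>0$ and reduced costs $s_\mu>0$ with
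\[ x_\mu(e)\,s_\mu(e)=\mu\qquad\text{for all }e\in E. \]
The pair is continuous in $\mu$, and tends to the optimal pair of the reference input as $\mu\to0$. Write $z_\mu$ for $s_\mu$ on the cost side and for $x_\mu$ on the flow side. On both sides, $\bval(g)=\langle g,z_\mu\rangle$ for all $g\in U$.

It is well known that the coordinates of a central point bound those of an optimal solution up to a polynomial factor, a fact that underlies the layered method of Vavasis and Ye~\cite{VY}. We show that this one central path bounds the optimal solutions of \emph{all} inputs in the cell. Call a threshold $\theta$ \emph{good at $\mu$} if every edge with $z_\mu(e)<\bar\theta/N$ belongs to $A(\theta)$.

\begin{lemma}\label{lem:expand}
Fix a side and $\mu>0$. Let $g$ be a circuit, and let $X$ be the maximum of $z_\mu$ on its support.
\begin{enumerate}
\item If $t>NX$ and all thresholds with $\bar\theta\ge t$ are good at $\mu$, then $g$ is a $Q$-combination of measured circuits whose scales $v$ satisfy $\bar v<t$.
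\item If all thresholds are good at $\mu$ and $\bval(g)\ge X/2$, then some measured circuit has a scale $v$ such that $\bar v\ge X/(4mQ)$, and $\val(g)\ge v/(8N)$ throughout the cell.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, let $\theta$ be the least threshold with $\bar\theta\ge t$, or $\amax$ if there is none. Then $g$ is in $A(\theta)$, so it is a $Q$-combination of measured circuits of scales $v<\theta$. These scales are themselves thresholds, so $\bar v<t$.

For the second part, take $t=2NX$ and let $v$ be the largest scale in the combination. Then $X/2\le\bval(g)\le2mQ\bar v$, which is the first bound. Moreover, $\bval(g)/\bar v\ge1/(4N)$, and Lemma~\ref{lem:transfer} with $\theta=v$ gives the second.
\end{proof}

The next lemma is the key step. Its conclusion is slightly stronger than goodness, because it also covers equality.

\begin{lemma}\label{lem:step}
Let $\theta$ be a threshold of one side. Suppose that all larger thresholds of this side, and all thresholds of the other side, are good at $\mu$. Then every edge with $z_\mu(e)\le\bar\theta/N$ belongs to $A(\theta)$.
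\end{lemma}
\begin{proof}
We write the proof for the cost side; for the flow side, exchange $s$ and $x$. Suppose that $s_\mu(e)\le\bar\theta/N$, but some input in the cell has $s^*(e)>\theta$. For this input, define
\[ w=s^*/\theta-s_\mu/\bar\theta\qquad\text{and}\qquad D=\{f\in E\mid s_\mu(f)<M\bar\theta/N\}. \]
Then $e\in D$ and $w(e)\ge1/2$. By the first part of Lemma~\ref{lem:expand} with $t=M\bar\theta$, and by Lemma~\ref{lem:transfer}, every circuit $g$ of this side in $D$ satisfies $|\langle g,w\rangle|\le1/(8N)$.

Apply Fact~\ref{fact:minty} to $e$. Edges outside $D$ are deleted, edges of $D$ with $|w(f)|<1/(4m)$ are free, and the remaining edges have the sign of $w(f)$. A circuit of this side would be in $D$ and would have $\langle g,w\rangle\ge1/2-1/4$, which is impossible. So we obtain a circuit $g$ of the other side with $g(e)=1$. Its edges $f$ are of three types.
\begin{enumerate}
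\item $f\in D$ and $g(f)=1$. Then $w(f)>0$, so $s^*(f)>0$ and hence $x^*(f)=0$.
\item $f\in D$ and $g(f)=-1$. Then $w(f)\le-1/(4m)$, so $s_\mu(f)\ge\bar\theta/(4m)\ge2m\,s_\mu(e)$. By centrality, $x_\mu(f)\le x_\mu(e)/(2m)$.
\item $f\notin D$. Then $s_\mu(f)\ge M\,s_\mu(e)$, so $x_\mu(f)\le x_\mu(e)/M$.
\end{enumerate}
Let $X\ge x_\mu(e)$ be the maximum of $x_\mu$ on the support of $g$. It is attained by an edge of the first type, and each edge of the other two types has $x_\mu(f)\le X/(2m)$. Hence $\bval(g)\ge X/2$. The second part of Lemma~\ref{lem:expand} now gives a measured scale $v$ with $\bar v\ge X/(4mQ)$ and
\[ \langle g,x^*\rangle=\val(g)\ge v/(8N). \]
On the other hand, an edge of the third type has $x_\mu(f)\le X/M\le\bar v/(2KN)$. The threshold $v/K$ is good, so this edge has $x^*(f)\le v/K$. Edges of the first two types contribute at most zero to $\langle g,x^*\rangle$. Thus $\langle g,x^*\rangle\le mv/K=v/(16N)$, a contradiction.
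\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stop}]
Let $\mathcal G$ be the set of $\mu>0$ at which all thresholds of both sides are good. We claim that $\mathcal G=(0,\infty)$.

First, $\mathcal G$ is nonempty. Every edge lies on a directed cycle, so $s_\mu(e)$ is at most the sum of the reference costs, and $x_\mu(e)\to\infty$ as $\mu\to\infty$. For large $\mu$, all thresholds of the flow side are then vacuously good. Applying Lemma~\ref{lem:step} to the thresholds of the cost side in decreasing order shows that they are good too.

Next, $\mu\in\mathcal G$ means that $z_\mu(e)\ge\bar\theta/N$ for each of the finitely many pairs $(e,\theta)$, on either side, with $e\notin A(\theta)$. So $\mathcal G$ is closed in $(0,\infty)$. By Lemma~\ref{lem:step}, all these inequalities are strict when $\mu\in\mathcal G$, so $\mathcal G$ is also open. This proves the claim.

Let $T$ be the optimal tree of the reference input. For $f\notin T$, let $g$ be its fundamental cycle, with $g(f)=1$. The reference optimal reduced costs vanish on $T$ and equal $\bval(g)>0$ on $f$. As $\mu\to0$, the maximum of $s_\mu$ on $g$ therefore tends to $\bval(g)$. For small $\mu$, the second part of Lemma~\ref{lem:expand} applies and shows that $\val(g)>0$ throughout the cell. The same argument on the flow side applies to the fundamental cut of each edge of $T$. These values are exactly the reduced costs and the flows determined by $T$. Hence $T$ is optimal for every input in the cell.
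\end{proof}

\end{document}
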